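\documentclass[reqno,11pt]{amsart}
\usepackage{geometry,mathtools,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\hH}{\widehat H}
\newcommand{\one}{\mathbf 1_{+}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Generic IDS H\"older exponents]{The acceleration determines the H\"older exponent
of the integrated density of states for generic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every Diophantine frequency and a generic analytic potential, the optimal local
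H\"older exponent of the integrated density of states equals $1/(2\omega)$ at every supercritical
energy, where $\omega$ is the acceleration. We also classify the exact local exponents for arbitrary
analytic potentials. At a supercritical energy of acceleration $k$, the only possible values are
$1,1/2,\dots,1/(2k)$, and each of them is produced at that energy by an arbitrarily small analytic
perturbation. No largeness or symmetry of the potential is assumed. The proof rests on a closing
lemma for the center cocycle of the Aubry dual, and on a degree argument that merges its Jordan
blocks through resonances of high order.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}

Let $\T=\R/\Z$. An analytic function $v:\T\to\R$ and an irrational number $\alpha$ define the
operators
\[
 (H_{v,\theta}u)_n=u_{n+1}+u_{n-1}+v(\theta+n\alpha)u_n,\qquad u\in\ell^2(\Z),
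\]
with common spectrum $\Sigma_v$ and integrated density of states (IDS)
\[
 N_v(E)=\int_\T\langle\delta_0,\mathbf 1_{(-\infty,E]}(H_{v,\theta})\delta_0\rangle\,d\theta .
\]
Write $L^v_t(E)$ for the Lyapunov exponent of the Schr\"odinger cocycle on the line $\im\theta=t$.
In Avila's global theory \cite{Av15}, the acceleration $\omega^v(E)$ is the right derivative of
$L^v_t(E)/(2\pi)$ at $t=0$, and it is an integer. The supercritical spectrum, where $L_0^v>0$, is
the union of the strata
\[
 \Sigma_{v,k}=\{E\in\R: L^v_0(E)>0,\ \omega^v(E)=k\},\qquad k\geqslant1 .
\]

At Diophantine frequencies, small potentials have a $1/2$-H\"older IDS \cite{HA09,AJ10}. In the
supercritical regime, H\"older continuity goes back to Goldstein--Schlag \cite{GS01,GS08}. You
\cite{You18} conjectured that the exponent is governed by the acceleration and should be
$1/(2\omega)$. Results at large coupling are due to Ge--You--Zhao \cite{GYZ} and
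Li--Wang--You--Zhou \cite{LWYZ}, and Ge--Jitomirskaya \cite{GJ24} obtained the exponent $1/2$ at
acceleration one. For every Diophantine $\alpha$ and every analytic $v$, Han--Schlag \cite{HS1,HS2}
proved that
\begin{equation}\label{e:HS}
 N_v\text{ is $\beta$-H\"older near each }E\in\Sigma_{v,k},\quad\text{for every }\beta<1/(2k).
\end{equation}

Much less is known in the opposite direction. The potential $2\lambda\cos(2\pi k\theta)$,
$\lambda>1$, has acceleration $k$ and a $1/2$-H\"older IDS. For any potential, the IDS is pointwise
Lipschitz at all supercritical energies outside a set of Hausdorff dimension zero \cite{GJ26}. The
first examples with an exponent below $1/2$ were found by Ye--You \cite{YY}. For each $k$, they tune
$k$ coefficients of a large trigonometric polynomial so that the exponent $1/(2k)$ appears at one
outer edge of the spectrum. That singularity is inherited from a zero of order $2k$ of a reference
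potential. This leaves open whether $1/(2\omega)$ describes only a few degenerate operators or is
the actual exponent of a general one.

\subsection{Main results and proof strategy}

We show that it is the actual exponent for a generic potential, at all supercritical energies at
once. Put $q=e^{2\pi i\alpha}$. Our standing assumption is that, for some $\gamma,\tau>0$,
\begin{equation}\label{e:dc}
 |q^j-1|\geqslant\gamma|j|^{-\tau},\qquad j\ne0 .
\end{equation}
Fix any $\varrho>0$. Let $X$ be the Banach space of real functions on $\T$ with
$\|v\|=\sum_j|\hat v_j|e^{2\pi\varrho|j|}<\infty$. The \emph{optimal local H\"older exponent}
$\mathfrak h(f,E)$ is the supremum of the $\beta\in(0,1]$ for which $f$ is $\beta$-H\"older on some
neighborhood of $E$. As in \cite{YY}, $d^-(N_v,E)$ and $d^+(N_v,E)$ are the lower and upper limits of
\[
 \frac{\log\bigl(N_v(E+r)-N_v(E-r)\bigr)}{\log r}\qquad(r\downarrow0),
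\]
and their common value, if there is one, is the \emph{exact local exponent}.

\begin{theorem}\label{t:generic}
Let $\alpha$ be Diophantine. For every $v$ in a dense $G_\delta$ subset of $X$ and every
supercritical $E\in\Sigma_v$,
\[
 \mathfrak h(N_v,E)=\mathfrak h(L_0^v,E)=\frac1{2\omega^v(E)} .
\]
Moreover, for these $v$ and every $k$, we have $d^-(N_v,E)=1/(2k)$ on a residual subset of
$\Sigma_{v,k}$.
\end{theorem}

For each $k$, the stratum $\Sigma_{v,k}$ is nonempty on an open set of potentials; see
Li--Wang--Wang--Zhou \cite{LWWZ} or Theorem~\ref{t:dual}(2) below. Thus, for every $\beta>0$, there
is a nonempty open set of analytic potentials in which the generic IDS is not $\beta$-H\"older.

Behind Theorem~\ref{t:generic} is a statement about every potential and every supercritical energy.

\begin{theorem}\label{t:class}
Let $\alpha$ be Diophantine, $v_0\in X$, $k\geqslant1$ and $E\in\Sigma_{v_0,k}$.
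\begin{enumerate}
\item The interval $[d^-(N_{v_0},E),d^+(N_{v_0},E)]$ contains one of the numbers
$1,\frac12,\dots,\frac1{2k}$. In particular, an exact local exponent is one of these numbers.
\item For each $m\in\{1,\dots,2k\}$ there are $v\in X$ arbitrarily close to $v_0$ such that
$E\in\Sigma_{v,k}$ and, with $c,C>0$ depending on $v$,
\[
 c\,r^{1/m}\leqslant N_v(E+r)-N_v(E-r)\leqslant C\,r^{1/m}\qquad\text{for all small }r>0 .
\]
For $m=2k$, the energy $E$ is in addition an endpoint of a component of $\R\setminus\Sigma_v$.
\end{enumerate}
\end{theorem}

Genericity is meant in the sense of Baire. We do not address whether the supremum defining
$\mathfrak h$ is attained.

The proof takes place in the $2k$-dimensional center of the Aubry dual \cite{GJYZ,GJ24}. As in
\cite{YY}, a singularity of order $1/m$ comes from a Jordan block of size $m$. Here, however, we
start from an arbitrary potential, so no degenerate reference matrix is given. We first prove a
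closing lemma: an accurate approximate conjugacy of the center to a nonresonant constant becomes
exact after a small change of $v$, and the characteristic polynomial is kept. Its main ingredient is
a transversality estimate that loses only a power of the size of the conjugacy, whatever the Jordan
structure.

The closing lemma gives a nearby potential with $2k$ simple multipliers on the unit circle. These
may be far apart. But a multiplier is defined only up to powers of $q$, so a tiny perturbation can
make two of them resonant. At such a resonance we merge the two blocks. For simple multipliers of
opposite signs this is a Krein collision. When one block has even size, we use the fact that
multiplication of real monic polynomials has nonzero degree. Neither argument needs a lower bound
for the resonant coupling.

Section~2 sets up the center and states the dual result. Section~3 contains the normal forms, and
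Section~4 the transversality estimate. The closing and merging arguments are in Section~5. In
Section~6 we estimate the IDS and deduce both theorems.

\section{Preliminaries and the dual construction}

\subsection{Analytic cocycles and Lyapunov exponents}

For a periodic matrix function $F$, put $\|F\|_h=\sum_j\|\widehat F(j)\|e^{2\pi h|j|}$,
$\langle F\rangle=\widehat F(0)$ and $F_+=F(\cdot+\alpha)$. The iterates of the cocycle $(\alpha,M)$
are denoted by $M^{(n)}$, $n\in\Z$. For a potential $w$, we write $w[z]=\sum_j\hat w_jz^j$, also when
$z$ is a matrix. The characteristic polynomial of $A$ is $\chi_A$. The letters $c,C$ stand for
positive constants.

We use the following facts from \cite{Av15,BJ02}. The Lyapunov exponent is continuous in the
analytic cocycle. The function $t\mapsto L_t$ is convex and piecewise affine, with slopes in
$2\pi\Z$, so the acceleration is upper semicontinuous. If $L_t>0$, the cocycle on $\im\theta=t$ is
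uniformly hyperbolic exactly when this function is affine near $t$. In that case, at zero energy,
$H_{v,\theta}$ is invertible on this line, and the formula for the derivative of the Lyapunov
exponent reads
\begin{equation}\label{e:slope}
 \partial_tL_t=\re\int_{\T+it}i\,v'(\theta)g_0(\theta)\,d\theta,\qquad
 g_n(\theta)=H_{v,\theta}^{-1}(0,n).
\end{equation}
These facts also hold for complex potentials.

From now on we absorb the energy into the potential. We fix $v_0\in X$ with $0\in\Sigma_{v_0,k}$,
$k\geqslant1$, and put $d=2k$.

\subsection{The dual model and its center}

The dual operators are
\[
 (\hH^v_x\psi)_m=\sum_j\hat v_j\psi_{m+j}+2\cos(2\pi(x+m\alpha))\psi_m .
\]
For real $v$ and $x$, they have the same spectrum and IDS as $H_{v,\theta}$. The shift
$(S\psi)_m=\psi_{m+1}$ satisfies $S\hH_x=\hH_{x+\alpha}S$. Let $\ell^2_t$ be the space with norm
$(\sum|\psi_m|^2e^{4\pi tm})^{1/2}$. For a small $\eta\in(0,\varrho/2)$, set
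\[
 \mathcal E=\ell^2_\eta+\ell^2_{-\eta},\qquad \mathcal K^v_x=\{\psi\in\mathcal E:\hH^v_x\psi=0\}.
\]
Let $\one$ be the indicator of $\{m\geqslant0\}$. The entries of $[\hH,\one]$ are
$O(e^{-2\pi\varrho(|m|+|m'|)})$, so this operator is of trace class from $\mathcal E$ to
$\ell^2_\eta\cap\ell^2_{-\eta}$. For real $v$, the form
$\Omega^v(\phi,\psi)=i\langle\phi,[\hH^v_x,\one]\psi\rangle$ on $\mathcal E$ is Hermitian and
independent of $x$. For real $x$ it satisfies Green's identity
\begin{equation}\label{e:green}
 \Omega^v(\phi,\psi)-\Omega^v(S\phi,S\psi)
 =i\Bigl(\overline{(\hH^v_x\phi)_0}\,\psi_0-\overline{\phi_0}\,(\hH^v_x\psi)_0\Bigr).
\end{equation}

The center and its form are due to Ge--Jitomirskaya \cite{GJ24}; see also
\cite[Proposition~4.1]{GJ26}. Weighted spaces and contour projections are used for this purpose in
\cite{LWYZ,LWWZ}. We prove the version with parameters that we need.

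\begin{proposition}\label{p:center}
There are $\eta,h_0>0$ and an open ball $\mathcal U\subset X$ centered at $v_0$ with the following
properties.
\begin{enumerate}
\item For $v$ in the complex ball of twice the radius and $|\im x|<3h_0$, the space $\mathcal K^v_x$
has a frame $\Psi^v(x):\CC^d\to\mathcal K^v_x$, periodic in $x$, with $S\Psi^v=\Psi^v_+M^v$. The
maps $\Psi$ and $M^{\pm1}$ are bounded and holomorphic in $(v,x)$.
\item $\|(M^{v_0})^{(n)}(x)\|\leqslant e^{o(|n|)}$, uniformly for $|\im x|<3h_0$.
\item For $v\in\mathcal U$ and real $x$, the form $\Omega^v$ has signature $(k,k)$ on
$\mathcal K^v_x$.
\item If $v\in\mathcal U$ and $M^v$ is continuously conjugate to a constant with unimodular
eigenvalues, then $0\in\Sigma_{v,k}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $L=L^{v_0}_0(0)$ and $h_0=L/(8\pi)$. Choose $\eta$ so that $L_t^{v_0}(0)=L+2\pi k|t|$ for
$|t|\leqslant2\eta$. By uniform hyperbolicity and unique ergodicity, the $g_n$ are holomorphic on
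$0<|\im\theta|<2\eta$ and locally uniformly $O(e^{-L|n|})$. The map
$\psi\mapsto\sum\psi_me^{-2\pi im\theta}$ identifies $\ell^2_t$ with $L^2(\T+it)$. It turns $\hH_x$
into $v_0+U_x+U_x^{-1}$, where $U_xf=e^{-2\pi ix}f(\cdot+\alpha)$. Hence, for $0<|t|\leqslant\eta$
and $|\im x|<4h_0$, the operator $\hH_x$ has the inverse $G^t=\sum_ng_nU_x^n$ on $\ell^2_t$.

If $\psi\in\mathcal K_x$, then $\one\psi=G^{-\eta}[\hH,\one]\psi$ and
$(1-\one)\psi=-G^{\eta}[\hH,\one]\psi$. Therefore
\[
 \Pi=(G^{-\eta}-G^{\eta})[\hH,\one]
\]
is a trace class projection of $\mathcal E$ onto $\mathcal K_x$. The average of $G^t$ over $x\in\T$
is multiplication by $g_0$. Computing the trace from the matrix entries and using \eqref{e:slope},
we get
\begin{equation}\label{e:trace}
 \re\int_\T\tr\bigl(G^t[\hH,\one]\bigr)dx
 =\re\frac1{2\pi i}\int_{\T+it}v'g_0\,d\theta=-\frac{\partial_tL_t}{2\pi}.
\end{equation}
So $\Pi$ has rank $2k$. A holomorphic bundle over an annulus is trivial, which gives $\Psi^{v_0}$.
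The inverses $G^{\pm\eta}$, and thus $\Pi$, continue holomorphically to $v$ near $v_0$. Setting
$\Psi^v=\Pi^v\Psi^{v_0}$ proves (1).

For $v_0$, holomorphy of the $g_n$ allows us to replace $G^{\pm\eta}$ by $G^{\pm t}$ in $\Pi$, for
any $0<t<\eta$. Thus $|\psi_m|\leqslant C_te^{2\pi t|m|}\|\psi\|_{\mathcal E}$ on
$\mathcal K_x^{v_0}$, and (2) follows.

For real $v,x$, the kernels satisfy $(G^{\eta})^*=G^{-\eta}$. So $\psi=\Pi\psi$ reads
$\psi_m=-i\,\Omega^v((G^\eta-G^{-\eta})\delta_m,\psi)$. The first argument lies in $\mathcal K_x^v$,
hence $\Omega^v$ is nondegenerate there. Now take the potential $v-ir$ with $r>0$ small. Its slopes
at $t=\pm\eta$ are $\pm2\pi k$. Its slope at $t=0$ is zero, because it is locally constant in $r>0$
and vanishes for large $r$. The operators $(G^0-G^\eta)[\hH,\one]$ and $(G^{-\eta}-G^0)[\hH,\one]$
split $\mathcal K_x^{v-ir}$ into the solutions that are square summable at $+\infty$ and at
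$-\infty$. Both summands have dimension $k$, by \eqref{e:trace}. On them $\Omega^v(\psi,\psi)$ equals
$2r\sum_{m\geqslant0}|\psi_m|^2$ and $-2r\sum_{m<0}|\psi_m|^2$ respectively, by \eqref{e:green}.
Letting $r\to0$ gives (3).

Shrink $\mathcal U$ so that $L^v_0(0)>0$ on it. The rank computation, applied to $v$ with a smaller
weight $\eta'$, shows that the solutions in $\ell^2_{\eta'}+\ell^2_{-\eta'}$ form a space of
dimension $2\omega^v(0)$. In case (4) all elements of $\mathcal K^v_x$ grow at most polynomially, so
this space is $\mathcal K^v_x$.
\end{proof}

Let $\Psi^v_j(x)$ be the $j$th row of the frame. By compactness, after shrinking $\mathcal U$, there
is $J$ such that
\begin{equation}\label{e:obs}
 |\xi|\leqslant C\sum_{|j|\leqslant J}|\Psi^v_j(x)\xi|\qquad(x\in\T,\ \xi\in\CC^d)
\end{equation}
for all $v$ in the complex ball.

\subsection{Reductions}

Let $0<h\leqslant h_0$ and $K\geqslant2$. An \emph{$(h,K,\eps)$-reduction} of $v\in\mathcal U$ is a
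pair $(B,A)$, where $A$ is a constant matrix with unimodular eigenvalues and
\begin{equation}\label{e:red}
 \|B^{\pm1}\|_h\leqslant K,\qquad \|B_+^{-1}M^vB-A\|_h\leqslant\eps .
\end{equation}
It is \emph{admissible} if all eigenvalues $\lambda,\mu$ of $A$ satisfy
\begin{equation}\label{e:adm}
 |q^j\mu-\lambda|\geqslant\min\{K^{-1},e^{-|j|^{1/3}}\},\qquad j\ne0 .
\end{equation}
The right side equals $K^{-1}$ for $|j|\leqslant\log^3K$, and the condition persists when $K$
increases. We call $v$ \emph{reducible of type $(m_1,m_2,\dots)$} if it has an admissible reduction
with $\eps=0$ in which the distinct eigenvalues of $A$ have algebraic multiplicities $m_1,m_2,\dots$.

\begin{theorem}\label{t:dual}
\begin{enumerate}
\item For each $1\leqslant m\leqslant d$, the potential $v_0$ is a limit of reducible potentials of
type $(m,1,\dots,1)$.
\item For each $\sigma>0$, the ball $\|v-v_0\|<\sigma$ contains a nonempty open set of potentials
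with $\Sigma_{v,k}\cap(-\sigma,\sigma)\ne\varnothing$.
\end{enumerate}
\end{theorem}

When \eqref{e:red} is in force, $a\lesssim b$ means $a\leqslant K^Cb$. Here $C$ depends only on the
fixed data, a lower bound for $h$ and an upper bound for $\|A^{\pm1}\|$. The letter $D$ denotes an
exponent that is sufficiently large in terms of the same quantities. The exponents hidden in
$\lesssim$ never depend on $D$.

To \emph{move the eigenvalues} of a matrix means to change the diagonal of a Schur form. Moving them
by at most $\sigma$ changes the matrix by at most $\sigma$. If two bounded monic polynomials of
degree $d$ differ by $\sigma$, their roots can be matched within $C\sigma^{1/d}$.

Reflection of the roots, $\lambda\mapsto1/\bar\lambda$, is an antiholomorphic involution on monic
polynomials with nonzero roots. A \emph{real chart} is a holomorphic chart in which it becomes
complex conjugation. Given $A$ with unimodular eigenvalues, choose $|z_0|=1$ at distance at least
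$1/d$ from them, and let $\varphi(z)=i(z_0+z)/(z_0-z)$. By Newton's identities,
\[
 \mathcal P(A')=\bigl(\tr\varphi(A')^j\bigr)_{j=1}^d
\]
is a real chart for $\chi_{A'}$ near $\chi_A$, with uniform bounds.

\section{Normal forms and almost reducibility}

The first lemma is a form of the elimination of nonresonant terms of Hou--You \cite{HY}.

\begin{lemma}\label{l:nf}
Let $A=\bigoplus_aA_a$ be bounded and $0<\kappa\leqslant1$. Let $\mathcal N$ be a set of triples
$(a,b,j)$ such that $|q^j\mu-\lambda|\geqslant\kappa$ for all eigenvalues $\lambda$ of $A_a$ and
$\mu$ of $A_b$. Let $\pi$ retain the Fourier blocks $\widehat F(j)_{ab}$ with
$(a,b,j)\in\mathcal N$. If $\|F\|_h\leqslant c\kappa^{d^2}$, there are $Y,F'$, holomorphic in
$(A,F)$, with
\begin{gather*}
 (I+Y_+)^{-1}(A+F)(I+Y)=A+F',\qquad \pi F'=0,\\
 \|Y\|_h\leqslant C\kappa^{-d^2}\|F\|_h,\qquad \|F'-(1-\pi)F\|_h\leqslant C\kappa^{-d^2}\|F\|_h^2 .
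\end{gather*}
\end{lemma}

\begin{proof}
By Cramer's rule, $\mathcal LY=Y_+A-AY$ has an inverse of norm at most $C\kappa^{-d^2}$ on the range
of $\pi$. It suffices to solve $Y=\mathcal L^{-1}\pi R$ and $F'=(1-\pi)R$, where $R=F+FY-Y_+F'$. In
the norm $\kappa^{d^2}\|Y\|_h+\|F'\|_h$, this is a contraction of a ball of radius $C\|F\|_h$.
\end{proof}

Resonant terms will be handled by conjugating with
\begin{equation}\label{e:rot}
 \Delta(x)=\bigoplus_ae^{-2\pi in_ax}I,\qquad n_a\in\Z .
\end{equation}
This replaces $A_a$ by $q^{n_a}A_a$ and makes the Fourier block $(a,b,n_b-n_a)$ constant.

\begin{lemma}\label{l:form}
Let $v\in\mathcal U$, and let \eqref{e:red} hold for a matrix $A$ whose eigenvalues, not necessarily
unimodular, satisfy $|q^j\bar\lambda\mu-1|\geqslant1/(2K)$ for $0<|j|\leqslant T$. Suppose
$e^{-2\pi hT}\leqslant\eps\leqslant K^{-D}$. Let $\Omega(x)$ be the Gram matrix of $\Omega^v$ in the
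frame $\Psi^vB$, and let $\Omega$ be its mean. Then
\[
 \|\Omega^{\pm1}\|\lesssim1,\qquad \|\Omega(\cdot)-\Omega\|_0+\|A^*\Omega A-\Omega\|\lesssim\eps .
\]
In a real chart with bounded derivative, the imaginary part of $\chi_A$ is $\lesssim\eps$.
\end{lemma}

\begin{proof}
We have $\|\Omega(\cdot)\|_h\lesssim1$, and $\|\Omega(x)^{-1}\|\lesssim1$ on $\T$. By
\eqref{e:green}, $\|A^*\Omega(\cdot+\alpha)A-\Omega(\cdot)\|_h\lesssim\eps$. The map
$Z\mapsto q^jA^*ZA-Z$ has eigenvalues $q^j\bar\lambda\mu-1$. This bounds the modes
$0<|j|\leqslant T$, and analyticity bounds the higher ones. The estimates follow. Finally,
$\Omega^{-1}(A^*)^{-1}\Omega$ differs from $A$ by $\lesssim\eps$, and its characteristic polynomial
is the reflection of $\chi_A$.
\end{proof}

For a reducible potential, the same argument shows that $\Omega(x)$ is constant and
$A^*\Omega A=\Omega$. The generalized eigenspaces of $A$ are then $\Omega$-orthogonal. In particular,
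each simple eigenvalue has a \emph{sign}, that of $\Omega$ on its eigenvector.

\begin{lemma}\label{l:meas}
Let $K$ be large. If $\lambda_1,\dots,\lambda_d$ are unimodular and
$|q^j\lambda_b-\lambda_a|\geqslant2/K$ for $0<|j|\leqslant\log^7K$, then there are distinct
unimodular numbers within $e^{-\log^2K}$ of them that satisfy \eqref{e:adm}.
\end{lemma}

\begin{proof}
Choose the new numbers independently and uniformly in the allowed arcs. The conditions with
$|j|\leqslant\log^7K$ hold automatically, and those with $a=b$ follow from \eqref{e:dc}. The others
fail with probability at most $Ce^{\log^2K}\sum_{j>\log^7K}e^{-j^{1/3}}=o(1)$.
\end{proof}

\begin{proposition}\label{p:ar}
For arbitrarily large $K$, the potential $v_0$ has an admissible
$(h_0/2,K,2e^{-\log^2K})$-reduction with $\|A\|\leqslant3$ and simple eigenvalues.
\end{proposition}

The proof has a qualitative and a quantitative part. The first is a case of almost reducibility for
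matrix cocycles, which is the subject of \cite{IM}; we claim no novelty for it or for the use of
invariant metrics. The second is a KAM scheme of the kind used in \cite{El92,HY,Ch13,GYZ}.

\begin{proof}
\emph{Step 1: conjugacy close to a unitary matrix.} Write $M=M^{v_0}$. For $\sigma>0$, the matrix
\[
 P(x)=\sum_{n\in\Z}e^{-2\sigma|n|}M^{(n)}(x)^*M^{(n)}(x),\qquad |\im x|=2h_0,
\]
is smooth and positive by Proposition~\ref{p:center}(2), and
$e^{-2\sigma}P\leqslant M^*P_+M\leqslant e^{2\sigma}P$. By Donaldson \cite[Theorem~1]{Do92}, a smooth
Hermitian metric given over the boundary of a compact bordered Riemann surface extends to a flat
metric on the holomorphic bundle. Hence there is an invertible holomorphic $\Phi$ on the strip
$|\im x|<2h_0$ in $\CC$, continuous up to the boundary, with $\Phi^*\Phi=P$ there and
$\Phi(x+1)=U\Phi(x)$ for a unitary $U$. By the maximum principle, $M_\sigma=\Phi_+M\Phi^{-1}$
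satisfies $\|M_\sigma^{\pm1}\|\leqslant e^\sigma$ on the strip.

Along a sequence $\sigma\to0$, we have $U\to U_0$, and $M_\sigma$ converges locally uniformly. The
limit is holomorphic and unitary, hence constant, and it commutes with $U_0$. Fix a branch of $\log$
near the spectrum of $U_0$. The periodic matrices $B_0=\Phi^{-1}e^{x\log U}$ conjugate $M$
arbitrarily close, in $\|\cdot\|_{h_0}$, to a constant unitary matrix.

\emph{Step 2: one KAM step.} Suppose that $M$ is conjugate to $A+F$, with $\|A^{\pm1}\|\leqslant2$,
$\|F\|_h\leqslant e^{-\ell}$ and $\ell$ large. Put $\kappa=e^{-\sqrt\ell}$. In the graph $\Gamma_s$,
join two eigenvalues if $|q^j\mu-\lambda|<\kappa$ for some $|j|\leqslant\ell^{20^s}$. Choose
$s\leqslant d^2$ with $\Gamma_s=\Gamma_{s+1}$, and let $T=\ell^{20^s}$. Spanning trees give integers
$|n_\lambda|\leqslant dT$ such that the numbers $q^{n_\lambda}\lambda$ in one component are within
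$2d\kappa$ of each other.

Group the eigenvalues that have the same component and the same $n_\lambda$. By \eqref{e:dc},
different groups are at least $\kappa$ apart. Choosing an orthonormal basis in each spectral
subspace gives $A=\bigoplus A_a$ without increasing $\|A^{\pm1}\|$. The change of basis and its
inverse have norm at most $\kappa^{-C}$.

Apply Lemma~\ref{l:nf} to all triples with $|j|\leqslant T^{20}$, except those in which $a,b$ belong
to one component and $j=n_b-n_a$. Its hypothesis follows from $\Gamma_s=\Gamma_{s+1}$ between
components, and from \eqref{e:dc} within a component. Then conjugate by \eqref{e:rot}. We obtain
$A'+F'$ with
\[
 A'=\bigoplus q^{n_a}A_a+O(e^{-\ell/2}),\qquad
 \|F'\|_{h-1/\ell}\leqslant e^{CT-2\pi T^{20}/\ell}\leqslant e^{-T^{18}} .
\]
The conjugacy of this step and its inverse have norm at most $e^{CT}$. The eigenvalues of $A'$
satisfy $|q^j\mu-\lambda|\geqslant\kappa/2$ for $0<|j|\leqslant T^{14}$.

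\emph{Step 3: iteration.} Repeat Step~2 with $\ell$ replaced by $T^{18}$. If the initial $\ell$ is
large, the width stays above $h_0/2$ and $\|A^{\pm1}\|\leqslant2$. Put $K=e^{T^2}$. After
sufficiently many steps, the total conjugacy, including $B_0$, and its inverse have norm at most $K$.
The error is $\eps\leqslant e^{-\log^9K}$, and the divisors are at least $3/K$ for
$0<|j|\leqslant\log^7K$.

The eigenvalues of $A'$ lie within $C\eps^{1/d}$ of the unit circle. To see this, consider
$f\mapsto((A'+tF')f)(\cdot-\alpha)$ on $L^2(\T,\CC^d)$. For $t=1$ its spectrum lies on the unit
circle, by Proposition~\ref{p:center}(2). If $A'$ has an eigenvalue at distance $\sigma$ from the
unit circle, some concentric circle between the two carries the resolvent bound $C\sigma^{-d}$ at
$t=0$. If $C\eps<\sigma^d$, the spectrum beyond that circle persists up to $t=1$, which is
impossible.

Move the eigenvalues to the unit circle, and then move them as in Lemma~\ref{l:meas}.
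\end{proof}

\section{Parameter transversality}

In this section $(B,A)$ is an $(h,K,\eps)$-reduction of $v\in\mathcal U$ with
$\eps\leqslant K^{-D}$, and $\widetilde M=B_+^{-1}M^vB$.

\subsection{Localized solutions and cyclicity}

We have $\|A^j\|\leqslant C(1+|j|)^{d-1}$, and therefore
$\|\widetilde M^{(j)}-A^j\|_h\leqslant C\eps e^{\pi\varrho|j|}$. The first bound also holds for the
companion matrix of $\chi_A$. So each $A^iv[q^nA]$, $0\leqslant i<d$, is a polynomial in $A$ of
degree less than $d$ with bounded coefficients. Define row vectors $u_n$ by
\[
 b(x)=\Psi^v_0(x)B(x)=\sum_nu_ne^{2\pi inx}.
\]
Then $\Psi_j^v(x)B(x)=b(x+j\alpha)\widetilde M^{(j)}(x)$. Taking Fourier coefficients in the dual
equation at site zero gives
\begin{equation}\label{e:u}
 |u_n|\lesssim e^{-2\pi h|n|},\qquad \sum_n\bigl|u_{n+1}+u_{n-1}+u_nv[q^nA]\bigr|\lesssim\eps .
\end{equation}

\begin{lemma}\label{l:cyc}
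\begin{enumerate}
\item Put $\nu_n(\xi)=\max_{0\leqslant i<d}|u_nA^i\xi|$. Then $|\xi|\lesssim\nu_0(\xi)+\nu_1(\xi)$.
\item Let $\theta\in\T$, $|\xi|=1$ and $|(A-e^{2\pi i\theta})\xi|\leqslant\sigma$. The sequence
$a_n=u_n\xi$ satisfies
\[
 \|a\|\lesssim1,\qquad\|H_{v,\theta}a\|\lesssim\sigma+\eps,\qquad 1\lesssim|a_0|+|a_1|+\sigma .
\]
\item If $g$ is a polynomial of degree less than $d$ with coefficient norm $|g|$, then
$|g|\lesssim\|g(A)\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $|\xi|=1$. By \eqref{e:obs} and the Cayley--Hamilton theorem, $1\lesssim\sum_n\nu_n(\xi)$. By
\eqref{e:u}, the sum may be restricted to $|n|\leqslant C\log K$. The recurrence gives
$\nu_n\leqslant e^{C|n|}(\nu_0+\nu_1+K^C\eps)$, and (1) follows. Part (2) follows from (1) and
\eqref{e:u}.

Part (3) is a quantitative form of Puig's Wronskian argument \cite{Pu04}. Let $\sigma$ be the minimum
over $|\zeta|=1$ of the second smallest singular value of $A-\zeta$. Two orthonormal singular
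vectors give sequences $a,a'$ as in (2). Summing the increments of their Wronskian yields
$|a_0a_1'-a_1a_0'|\lesssim\sigma+\eps$. So some unit combination of the two vectors gives a sequence
whose entries at $0$ and $1$ are $\lesssim(\sigma+\eps)^{1/2}$. By (2), $1\lesssim\sigma$.

If $g(A)=0$ with $|g|=1$, then $A$ has an eigenspace of dimension at least two, and $\sigma=0$. The
\L ojasiewicz inequality \cite[Corollary~2.6.7]{BCR}, on the compact semialgebraic set of pairs
$(A,g)$ under consideration, therefore gives $\sigma^C\leqslant C\|g(A)\|$.
\end{proof}

In particular, for a reducible potential each eigenvalue of $A$ has a single Jordan block.

\subsection{Variation of the potential}

Assume now that the reduction is admissible, that $\eps=K^{-D}$, and that $K$ is large in terms of
$D$. Lemma~\ref{l:form} applies with $T=\log^3K$. Put $y_n=\Omega^{-1}u_n^*$. Since $v$ is real and
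$\|\Omega^{-1}A^*\Omega-A^{-1}\|\lesssim\eps$, taking adjoints in \eqref{e:u} and in
Lemma~\ref{l:cyc}(1) gives
\begin{equation}\label{e:y}
 \sum_n\bigl|y_{n+1}+y_{n-1}+v[q^nA]y_n\bigr|\lesssim\eps,\qquad
 |\xi|\lesssim\max_{n\in\{0,1\},\ 0\leqslant i<d}|\xi^*A^iy_n| .
\end{equation}
For $w$ in the complexification of $X$, let
$\dot A(w)=\langle B_+^{-1}\,\partial_tM^{v+tw}|_{t=0}\,B\rangle$. The next identity is of
Hellmann--Feynman type; compare \cite{LWWZ}.

\begin{lemma}\label{l:var}
If $Z$ commutes with $A$ and $\Lambda_Z(w)=-i\sum_nu_n\,w[q^nA]\,Z\,y_n$, then
\[
 \bigl|\tr(ZA^{-1}\dot A(w))-\Lambda_Z(w)\bigr|\lesssim\eps\|w\|\|Z\| .
\]
For an exact admissible reduction, the left side is zero.
\end{lemma}

\begin{proof}
Let $\Xi^w(x)$ be the matrix of $\Omega^v$-pairings between the columns of $\Psi^vB$ and those of
$\Psi^{v+w}B$. By \eqref{e:green},
\[
 \Xi^w-\widetilde M^*\,\Xi^w_+\,B_+^{-1}M^{v+w}B=i\,b^*\sum_j\hat w_j\Psi_j^{v+w}B\qquad\text{on }\T .
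\]
Differentiate at $w=0$, average over $\T$, and multiply on the left by $\Omega^{-1}$. With
$Y=\Omega^{-1}\langle\dot\Xi\rangle$, this gives
\[
 Y-A^{-1}YA-A^{-1}\dot A(w)=i\sum_ny_nu_n\,w[q^nA],
\]
up to an error $\lesssim\eps\|w\|$ that vanishes in the exact case. Multiply by $Z$ and take the
trace. The two terms containing $Y$ cancel.
\end{proof}

\begin{proposition}\label{p:tr}
The map $X\to\R^d$, $w\mapsto\re\,\mathrm d\mathcal P(A)\dot A(w)$, has a linear right inverse of norm
$\lesssim1$.
\end{proposition}

\begin{proof}
Take a unit vector $(c_j)\in\R^d$, and put $f=\sum c_j\varphi^j$ and $Z=Af'(A)$. The corresponding
component of $\mathrm d\mathcal P(A)\dot A(w)$ is $\tr(ZA^{-1}\dot A(w))$. By duality and
Lemma~\ref{l:var}, it suffices to find a real $w$ with $\|w\|\leqslant1$ and
$1\lesssim|\re\Lambda_Z(w)|$.

For real $w$, the function $-izf'(z)w[q^nz]$ is real on the unit circle. By Lemma~\ref{l:form}, its
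value at $A$, multiplied on the right by $\Omega^{-1}$, is Hermitian up to $\lesssim\eps\|w\|$. Hence
$|\im\Lambda_Z(w)|\lesssim\eps\|w\|$. It is thus enough to prove $1\lesssim\|\Lambda_Z\|$, where the
norm is taken over complex $w$.

We have $f'(z)=(z_0-z)^{-d-1}g(z)$ with $\deg g<d$ and $|g|\geqslant c$. So $1\lesssim\|Z\|$, by
Lemma~\ref{l:cyc}(3). Set
\[
 s(n,m)=\max_{0\leqslant i<d}|u_nA^iZy_m|,\qquad t_n=s(n-1,n)+s(n,n-1).
\]
Lemma~\ref{l:cyc}(1) and \eqref{e:y} give $1\lesssim s(0,0)+s(1,1)+t_1$. The recurrences for $u_n$
and $y_n$ give $t_n\leqslant t_{n+1}+Cs(n,n)+e_n$, with $\sum e_n\lesssim\eps$. Since $t_n\to0$, we
conclude that
\begin{equation}\label{e:diag}
 1\lesssim\sum_ns(n,n).
\end{equation}

Next we isolate one term of $\Lambda_Z$ by interpolation. For $1\leqslant T\leqslant\log^3K$, let
\[
 Q(z)=\prod_{0<|j|\leqslant T}\chi_A(q^{-j}z).
\]
We use the standard sine product estimate (\cite{AJ09}, \cite[Lemma~2.2]{GJ26}): uniformly for
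$|\zeta|=1$, the product of $|1-\zeta q^j|$ over $T$ consecutive $j$, with the smallest factor
omitted, is $e^{o(T)}$. It gives $|Q|\leqslant e^{o(T)}$ on the unit circle. Together with
\eqref{e:adm}, it gives $|Q(\lambda)|\geqslant K^{-2d}e^{-o(T)}$ at the eigenvalues of $A$.

Apply Cramer's rule to the value of $Q$ at the companion matrix of $\chi_A$. For each
$0\leqslant i<d$, we obtain a polynomial $R$ of degree less than $d$ with $QR\equiv z^i$ modulo
$\chi_A$ and $|R|\lesssim e^{o(T)}$. Given $n_0$, define $w[z]=(QR)(q^{-n_0}z)$. Then
\[
 w[q^{n_0}A]=A^i,\qquad w[q^nA]=0\quad(0<|n-n_0|\leqslant T).
\]
Moreover $\|w\|\lesssim e^{CT}$, while $\|w[q^nA]\|\lesssim e^{\pi hT}$ for all $n$. For
$|n_0|\leqslant T/2$, all the remaining terms of $\Lambda_Z(w)$ have $|n|>T/2$. So \eqref{e:u} yields
\[
 s(n_0,n_0)\lesssim e^{CT}\|\Lambda_Z\|+e^{-\pi hT}.
\]
Inserting this in \eqref{e:diag}, and using \eqref{e:u} for $|n|>T/2$, we get
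$1\lesssim T(e^{CT}\|\Lambda_Z\|+e^{-\pi hT})$. Take $T$ to be a large constant multiple of $\log K$.
The second term is then absorbed, and $1\lesssim\|\Lambda_Z\|$.
\end{proof}

\section{Reducibility at zero energy}

\subsection{A closing lemma}

As in \cite{PS06,YY}, we remove the constant obstruction at each KAM step by correcting parameters.

\begin{proposition}\label{p:close}
Let $D$ be large, and let $K$ be large in terms of $D$ and the distance from $v$ to
$\partial\mathcal U$. Suppose that $v$ has an admissible $(h,K,K^{-D})$-reduction $(B,A)$. Then there
are $v'\in\mathcal U$, an invertible $B'$ and a constant $A'$ with
\[
 (B'_+)^{-1}M^{v'}B'=A',\qquad\chi_{A'}=\chi_A,\qquad
 \|v'-v\|+\|B'-B\|_{h/2}+\|A'-A\|\leqslant K^{-2}.
\]
In particular, $v'$ is reducible.
\end{proposition}

\begin{proof}
Let $W$ be the right inverse from Proposition~\ref{p:tr}. For $t\in\R^d$ with
$|t|\leqslant K^{-D/2}$, apply Lemma~\ref{l:nf} to $B_+^{-1}M^{v+Wt}B$, with one block,
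$\kappa=K^{-1}$ and the modes $0<|j|\leqslant\log^3K$. The result is a constant
\[
 A_t=A+\dot A(Wt)+O(K^{C-D})
\]
plus an error of norm at most $e^{-\log^2K}$ on the strip of width $h-1/\log K$. Thus
$\re\mathcal P(A_t)=\mathcal P(A)+t+O(K^{C-D})$. By Brouwer's theorem,
$\re\mathcal P(A_t)=\mathcal P(A)$ for some such $t$. Lemma~\ref{l:form} gives
$|\im\mathcal P(A_t)|\lesssim e^{-\log^2K}$. So we can move the eigenvalues of $A_t$ to those of $A$
at a cost of $e^{-c\log^2K}$.

This produces an admissible $(h-1/\log K,K^2,K^{-2D})$-reduction of $v+Wt$ with the same
characteristic polynomial. The changes in $v$, $B^{\pm1}$ and $A$ are at most $K^{-3}$. Repeat the
step with $K^2,K^4,\dots$. The widths stay above $h/2$ and the constant matrices stay bounded, so
one $D$ serves for all steps. The limit has the required properties.
\end{proof}

\subsection{Merging Jordan blocks}

Let $v$ be reducible through $(B,A)$ on a strip of width $h$. After a constant change of basis,
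$A=\bigoplus A_a$, where $A_a$ has size $m_a$ and a single eigenvalue $\lambda_a$, and the
$\lambda_a$ are distinct. Constants may now depend on this reduction.

\begin{lemma}\label{l:loc}
For small $\delta$ and complex $\|w\|\leqslant\delta$, there are $B_w=B(I+O(\delta^{1/2}))$ and
$A(w)=\bigoplus A_a(w)$, holomorphic in $w$, with
\[
 \|(B_w)_+^{-1}M^{v+w}B_w-A(w)\|_{h/2}\leqslant e^{-c\log^2\delta},\qquad
 A_a(w)=A_a+\dot A(w)_{aa}+O(\delta^{3/2}).
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:nf} to all triples with $|j|\leqslant\log^2\delta$ other than $(a,a,0)$. By
\eqref{e:adm}, we may take $\kappa=\delta^{o(1)}$.
\end{proof}

\begin{proposition}\label{p:merge}
Let $v$ be reducible of type $(m_1,m_2,m_3,\dots)$. Suppose that either
\begin{enumerate}
\item[(i)] $m_1$ is even, or
\item[(ii)] $m_1=m_2=1$, and $\lambda_1,\lambda_2$ have opposite signs.
\end{enumerate}
Then $v$ is a limit of reducible potentials of type $(m_1+m_2,m_3,\dots)$.
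\end{proposition}

\begin{proof}
\emph{Step 1: choice of a resonance.} Let $\delta\to0$. By a measure estimate and \eqref{e:dc}, there
are unimodular $\lambda_a'$, $a\ne2$, within $\delta^2$ of $\lambda_a$, such that
\begin{equation}\label{e:tgt}
 |q^j\lambda_b'-\lambda_a'|\geqslant\delta^3(1+|j|)^{-\tau-2}
 \qquad\text{for }a,b\ne2,\text{ unless }a=b\text{ and }j=0 .
\end{equation}
Orbit segments of length $\delta^{-C}$ of a Diophantine rotation are $\delta^2$-dense. So there is an
integer $n\in[\delta^{-1},\delta^{-C}]$ for which $\lambda_2':=q^{-n}\lambda_1'$ is within $\delta^2$
of $\lambda_2$.

\emph{Step 2: parameters.} The nonleading coefficients of the characteristic polynomials of the
matrices $-i\log(A_a(w)/\lambda_a)$ are the coordinates $p(w)$ of $\chi_{A(w)}$ in a real chart. By
Proposition~\ref{p:tr} and Lemma~\ref{l:loc}, there is a fixed linear map $W:\R^d\to X$ with
$\re p(Wt)=t+O(\delta^{3/2})$ for $|t|\leqslant c\delta$. By Cauchy's estimate, the derivative is
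$I+O(\delta^{1/2})$. Hence $\re p$ can serve as the parameter on a ball of radius $c\delta$. By
Lemma~\ref{l:form}, with $K=1/\delta$ and $T=\log^2\delta$, both $|\im p|$ and the error in
Lemma~\ref{l:loc} are at most $\eps:=e^{-c\log^2\delta}$.

The parameter corresponding to the eigenvalues $\lambda_a'$ has size $O(\delta^2)$. We center the
coordinates there and translate the variable of each polynomial. This gives real potentials $v_s$,
within $\delta$ of $v$ and continuous in $s\in\R^d$, $|s|\leqslant\rho:=\eps^{1/(2d)}$, whose blocks
satisfy
\[
 \det\bigl(y+i\log(A_a(s)/\lambda_a')\bigr)=y^{m_a}+s_a(y)+O(\eps).
\]
Here $s=(s_a)$, and $s_a$ is a real polynomial of degree less than $m_a$. The eigenvalues of $A_a(s)$
are within $C\rho^{1/d}$ of $\lambda_a'$, which is less than every power of $\delta$.

\emph{Step 3: the resonant normal form.} Apply Lemma~\ref{l:nf} to $\bigoplus A_a(s)$ and all triples
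with $|j|\leqslant n^3$, other than $(a,a,0)$, $(1,2,n)$ and $(2,1,-n)$. By \eqref{e:tgt}, we may
take $\kappa=\delta^C$. Then conjugate by \eqref{e:rot}, with $n_2=n$ and all other $n_a=0$. We
obtain \eqref{e:red} for $v_s$, with width $h/4$, $K=e^{Cn}$, error $e^{-cn^3}$, and a constant
matrix
\[
 \tilde A=\tilde A_{12}\oplus\tilde A_3\oplus\cdots,\qquad
 \tilde A_{12}=A_1(s)\oplus q^nA_2(s)+O(\eps),\qquad\tilde A_a=A_a(s)+O(\eps).
\]
Everything is continuous in $s$. Put $X_{12}=-i\log(\tilde A_{12}/\lambda_1')$ and
$X_a=-i\log(\tilde A_a/\lambda_a')$ for $a\geqslant3$. Let $\tilde p(s)\in\CC^d$ collect the
nonleading coefficients of their characteristic polynomials. Lemma~\ref{l:form}, with $T=n^3$, gives
$|\im\tilde p(s)|\leqslant e^{-cn^3}$. We claim that
\begin{equation}\label{e:goal}
 |\tilde p(s)|\leqslant e^{-cn^3}\qquad\text{for some }|s|\leqslant\rho .
\end{equation}

\emph{Step 4: proof of \eqref{e:goal} in case \textup{(i)}.} We have $\re\tilde p=\Theta+O(\eps)$,
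where
\[
 \Theta(s)=\bigl((y^{m_1}+s_1)(y^{m_2}+s_2)-y^{m_1+m_2},\ s_3,\ \dots\bigr).
\]
The roots of all the polynomials $y^{m_a}+s_a$ are $O(|\Theta(s)|^{1/d})$. So on $|s|=\rho$ we have
$|\Theta|\geqslant c\rho^d=c\eps^{1/2}\gg\eps$. It suffices to show that $\Theta$ has nonzero degree
at the origin, for then $\re\tilde p$ has a zero.

Up to a fixed sign, the Jacobian of $\Theta$ is the resultant of $P_1=y^{m_1}+s_1$ and
$P_2=y^{m_2}+s_2$. Choose a real monic polynomial close to $y^{m_1+m_2}$ with simple roots, at most
one of them real. It has real factorizations $P_1P_2$. In each of them $P_1$ has no real root,
because $m_1$ is even. The resultant $\prod_{P_1(y)=0}P_2(y)$ is therefore a product of squared
moduli, and is positive. All preimages count with the same sign, so the degree is nonzero.

\emph{Step 5: proof of \eqref{e:goal} in case \textup{(ii)}.} We may assume that the form of the
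exact reduction is $J_0=\pm\diag(1,-1)$ on the first two coordinates. On $\T$, the new conjugacy is
$B(I+o(1))\Delta$, and $\Delta$ is unitary and scalar on each block. So the upper left $2\times2$
corner of the new mean Gram matrix is $J_0+o(1)$. By Lemma~\ref{l:form}, $\tilde A_{12}$ preserves
this corner up to $e^{-cn^3}$. A Gram--Schmidt change of basis $I+o(1)$, continuous in $s$, makes the
corner equal to $J_0$. In this basis,
\[
 X_{12}=\begin{pmatrix}x_1&z\\-\bar z&x_2\end{pmatrix}+O(e^{-cn^3}),\qquad
 x_1=-s_1+o(\rho),\quad x_2=-s_2+o(\rho),\quad z=o(\rho),
\]
where $x_1,x_2$ are real and $x_1,x_2,z$ are continuous in $s$. The map
\[
 s\longmapsto(|z|-x_1,\ -|z|-x_2,\ \re\tilde p_3,\ \dots)=s+o(\rho)
\]
has a zero, by Brouwer's theorem. There the displayed $2\times2$ matrix has zero trace and zero
determinant, which gives \eqref{e:goal}.

\emph{Step 6: closing.} By \eqref{e:goal}, at a cost of $e^{-cn^3}$ we can move all eigenvalues of
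$\tilde A_{12}$ to $\lambda_1'$, and those of $\tilde A_a$ to $\lambda_a'$. Since $K=e^{Cn}$ and
$n\geqslant1/\delta$, condition \eqref{e:tgt} implies \eqref{e:adm}. The error is less than every
fixed power of $K^{-1}$ as $\delta\to0$. The width $h/4$ and the bound on $\tilde A$ do not depend on
$\delta$. Proposition~\ref{p:close} gives a reducible potential of the desired type within $2\delta$
of $v$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:dual}}

\begin{proof}[Proof of \textup{(1)}]
By Propositions~\ref{p:ar} and~\ref{p:close}, $v_0$ is a limit of reducible potentials of type
$(1,\dots,1)$. A Jordan block of size two has signature $(1,1)$, since its eigenvector is isotropic.
The total signature is $(k,k)$. So, as long as all blocks have size at most two, the simple
eigenvalues are evenly divided between the two signs. We can therefore apply
Proposition~\ref{p:merge}(ii) $\lfloor m/2\rfloor$ times. We then use Proposition~\ref{p:merge}(i) to
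merge the resulting blocks, together with one simple eigenvalue if $m\geqslant3$ is odd.
\end{proof}

Suppose that $v$ is reducible of type $(d)$, with eigenvalue $\mu$ and eigenvector $e$. The matrix
$\adj(\mu-A)$ has rank one. As $e^*\Omega$ is a left eigenvector, it is a nonzero multiple of
$ee^*\Omega$. Lemma~\ref{l:var}, applied to the constant function $w=1$, shows that
\begin{equation}\label{e:beta}
 \beta_0:=\tr\bigl(\adj(\mu-A)\dot A(1)\bigr)\ne0 .
\end{equation}
Indeed, $\beta_0$ is a nonzero multiple of $\sum_n|u_ne|^2$, which is positive by
Lemma~\ref{l:cyc}(1).

\begin{proof}[Proof of \textup{(2)}]
Start from a potential $v$ of type $(d)$ close to $v_0$. We first split its eigenvalue into simple
eigenvalues that move at different speeds with the energy. Choose distinct reals $r_a$ for which the
numbers $R_a=\prod_{b\ne a}(r_a-r_b)$ are distinct. For large $K$, put $s=K^{-D-1}$.
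Lemma~\ref{l:meas} provides numbers $\lambda_a=\mu e^{isr_a}+o(s)$ satisfying \eqref{e:adm}. Move the
eigenvalues of $A$ to them and apply Proposition~\ref{p:close}. This gives exact reductions
$(v',B',A')$ that converge to $(v,B,A)$ as $K\to\infty$. The derivative of $\lambda_a$ in the
direction $\dot A'(1)$ is
\[
 \dot\lambda_a=\frac{\tr(\adj(\lambda_a-A')\dot A'(1))}{\prod_{b\ne a}(\lambda_a-\lambda_b)}
 =\frac{\beta_0+o(1)}{(i\mu s)^{d-1}R_a}.
\]
Fix $K$ so large that the numbers $\dot\lambda_a/\lambda_a$ are distinct, and diagonalize $A'$.

Let $\delta$ be small, and let $w$ be any real function with $\|w\|<\delta/2$. Put $\delta_0=\delta/4$,
$\delta_{i+1}=\delta_i^3$ and $E_0=0$. We construct real numbers $E_i$ such that, on the disk
$|E-E_i|\leqslant\delta_i$, the cocycle $M^{v'+w-E}$ is conjugate, holomorphically in $E$, to
$\diag(\lambda_a(E))+F$, where
\[
 \|F\|\leqslant\delta_i^{10d^2},\qquad\lambda_a(E)=\lambda_a+O(\delta),\qquad
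 \partial_E\lambda_a(E)=-\dot\lambda_a+O(\delta^{1/2}).
\]
For $i=0$ this is Lemma~\ref{l:loc}.

At step $i$, put $T=|\log\delta_i|^3$. For $a\ne b$, the ratio $\lambda_a(E)/\lambda_b(E)$ is
bi-Lipschitz, with constants independent of $i$. So the real $E$ with
$|q^j\lambda_b(E)-\lambda_a(E)|<\delta_i^2$ for some $a,b$ and $0<|j|\leqslant T$ have measure
$O(T\delta_i^2)$; for $a=b$ there are none, by \eqref{e:dc}. Choose $E_{i+1}$ outside this set and
within $\delta_i/2$ of $E_i$. On the disk of radius $2\delta_{i+1}$ about it, apply Lemma~\ref{l:nf}
with $\kappa=\delta_i^2/2$ to all triples with $|j|\leqslant T$ other than $(a,a,0)$. After reducing
the width by $1/|\log\delta_i|$, the error is at most
$e^{-\log^2\delta_i}\leqslant\delta_{i+1}^{10d^2}$. On the next disk, the conjugacy, the eigenvalues
and their derivatives have changed by $O(\delta_i)$. These changes and the losses of width are
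summable, so the induction continues.

At $E=\lim E_i$, the cocycle is conjugate to a constant diagonal matrix by a conjugacy close to $B'$.
The diagonal entries of the Gram matrix do not vanish on $\T$, and
$|\lambda_a(E)|^2\Omega_{aa}(x+\alpha)=\Omega_{aa}(x)$. Averaging gives $|\lambda_a(E)|=1$. By
Proposition~\ref{p:center}(4), $E\in\Sigma_{v'+w,k}$. Since $|E|\leqslant\delta$ and $w$ ranges over
a ball, the proof is complete.
\end{proof}

\section{Proofs of Theorems~\ref{t:generic} and~\ref{t:class}}

\subsection{IDS estimates}

\begin{proposition}\label{p:ids}
Let $(B,A)$ be an $(h,K,\eps)$-reduction of $v\in\mathcal U$. Suppose that the distinct eigenvalues
of $A$ are at least $1/K$ apart, and let $m$ be their largest multiplicity. Then
\[
 r^{1/m}\lesssim N_v(r)-N_v(-r)\lesssim r^{1/m}\qquad\text{for }r>0,\quad
 K^D\eps\leqslant r\leqslant K^{-D}.
\]
\end{proposition}

\begin{proof}
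\emph{Lower bound.} Let $\zeta=e^{2\pi i\theta}$ lie within $K^{-C_1}r^{1/m}$ of an eigenvalue of
multiplicity $m$. The matrix $\adj(\zeta-A)$ is a monic polynomial of degree $d-1$ in $A$. By
Lemma~\ref{l:cyc}(3), normalizing its largest column gives a unit vector $\xi$ with
\[
 |(A-\zeta)\xi|\lesssim|\chi_A(\zeta)|\lesssim K^{-C_1}r .
\]
Let $a$ be the sequence from Lemma~\ref{l:cyc}(2), and let $P=\mathbf 1_{(-r,r]}(H_{v,\theta})$. Then
\[
 \|a-Pa\|\leqslant r^{-1}\|H_{v,\theta}a\|\lesssim K^{-C_1}+K^{-D}.
\]
For large $C_1$ and $D$ it follows that $1\lesssim|(Pa)_0|+|(Pa)_1|$, and so
$1\lesssim\|P\delta_0\|^2+\|P\delta_1\|^2$. Integration over these $\theta$ gives the lower bound.

\emph{Upper bound.} For real $x$, let $\psi=(\hH^v_x-ir)^{-1}\delta_0\in\ell^2$, so that
$r\|\psi\|^2=\im\psi_0$. Let $G^\eta$ be the inverse of the same operator on $\ell^2_\eta$. Then
$\phi=\psi-G^\eta\delta_0$ lies in $\mathcal K_x^{v-ir}$, and $G^\eta\delta_0$ has bounded $\ell^2$
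norm on $[-J,\infty)$. Write $S^j\phi=(\Psi^{v-ir}B)(x+j\alpha)\,\xi_j$. By \eqref{e:obs} and
\eqref{e:red},
\[
 \sum_{j\geqslant0}|\xi_j|^2\lesssim1+\|\psi\|^2,\qquad|\psi_0|\lesssim1+|\xi_0|,\qquad
 |\xi_{j+1}-A\xi_j|\lesssim r|\xi_j| .
\]

Put $T=\lceil r^{-1/m}\rceil$. The spectral projections of $A$ have norm $\lesssim1$, so
$\|A^j\|\lesssim(1+j)^{m-1}$. Each spectral component of $A^j\xi_0$ has the form $\lambda^jp(j)$,
where $p$ is a vector polynomial of degree less than $d$. Such polynomials satisfy
$T|p(0)|^2\leqslant C\sum_{0\leqslant j<T}|p(j)|^2$. Duhamel's formula and Young's inequality now
give
\[
 T|\xi_0|^2\lesssim\sum_{0\leqslant j<T}|A^j\xi_0|^2
 \lesssim(1+rT^m)^2\sum_{0\leqslant j<T}|\xi_j|^2\lesssim1+\frac{|\psi_0|}r .
\]
Hence $|\psi_0|\lesssim1+(rT)^{-1}$, and
$N_v(r)-N_v(-r)\leqslant2r\int_\T\im\psi_0\,dx\lesssim r^{1/m}$.
\end{proof}

\subsection{Exact exponents}

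\begin{proof}[Proof of Theorem~\ref{t:class}]
We may take $E=0$.

(1) Take a reduction from Proposition~\ref{p:ar}, and put $K_i=\exp((\log K)^{1+i/(2d^2)})$ for
$0\leqslant i\leqslant d^2$. For some $i<d^2$, no distance between two eigenvalues lies in
$[K_{i+1}^{-1},K_i^{-1})$. The eigenvalues then form clusters of diameter less than $K_{i+1}^{-1}$.
Move each cluster to one of its members. This gives an $(h_0/2,K_i,2/K_{i+1})$-reduction to which
Proposition~\ref{p:ids} applies. At $r=\exp(-\sqrt{\log K_i\log K_{i+1}})$ we obtain
$N_{v_0}(r)-N_{v_0}(-r)=r^{1/m+o(1)}$, with $1\leqslant m\leqslant d$. Let $K\to\infty$ along a
sequence on which $m$ is constant.

(2) Take $v$ from Theorem~\ref{t:dual}(1). Proposition~\ref{p:center}(4) gives $0\in\Sigma_{v,k}$.
Proposition~\ref{p:ids}, with $\eps=0$ and $K$ fixed, gives the two-sided bound.

Let $m=d$. Apply Lemma~\ref{l:loc} with the small real constant $w=-E'$ and $\delta=|E'|$. By
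\eqref{e:beta}, the eigenvalues $\mu e^{iy}$ of $A(-E')$ satisfy $y^d=\beta_1E'(1+o(1))$, with a
constant $\beta_1\ne0$. Since $d$ is even, for one sign of $E'$ all of them have
$|\im y|\geqslant c|E'|^{1/d}$. The resolvent of $A(-E')$ on the unit circle is then $O(1/|E'|)$,
whereas the error is $e^{-c\log^2|E'|}$. So $M^{v-E'}$ has an exponential dichotomy, and
$\hH^v_x\psi=E'\psi$ has no nonzero polynomially bounded solution. By the Schnol--Berezanskii theorem,
a punctured one-sided neighborhood of $0$ is free of spectrum.
\end{proof}

\subsection{Generic potentials}

\begin{proof}[Proof of Theorem~\ref{t:generic}]
For $k,n\geqslant1$, let $\mathcal O_{k,n}\subset X\times\R$ consist of the pairs $(v,E)$ such that
\[
 N_v(E+r)-N_v(E-r)>r^{\frac1{2k}+\frac1n}\qquad\text{for some }0<r<1/n .
\]
This set is open, since $N_v(E)$ is jointly continuous. For an open interval $I$ with rational
endpoints, let $\mathcal G_{k,n,I}$ be the interior of
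\[
 \{v\in X:\ (v,E)\in\mathcal O_{k,n}\text{ for some }E\in I\cap\Sigma_{v,k}\}.
\]

Suppose $E\in I\cap\Sigma_{v,k}$. By Theorem~\ref{t:class}(2), there is $v'$ arbitrarily close to $v$
with $E\in\Sigma_{v',k}$ and $(v',E)\in\mathcal O_{k,n}$. Apply Theorem~\ref{t:dual}(2) with base
potential $v'-E$. As $\mathcal O_{k,n}$ and $I$ are open, it shows that $v'$ lies in the closure of
$\mathcal G_{k,n,I}$. Hence so does $v$.

Let $\mathcal R$ be the complement of the union of the boundaries of the open sets
$\mathcal G_{k,n,I}$. It is a dense $G_\delta$. If $v\in\mathcal R$ and $I$ meets $\Sigma_{v,k}$, then
$v\in\mathcal G_{k,n,I}$ for all $n$. So each set $\{E\in\Sigma_{v,k}:(v,E)\in\mathcal O_{k,n}\}$ is
open and dense in $\Sigma_{v,k}$. This stratum is locally closed in $\R$, hence a Baire space. On the
intersection over $n$ we have $d^-(N_v,E)\leqslant1/(2k)$, and \eqref{e:HS} gives equality.

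Every neighborhood of a point $E\in\Sigma_{v,k}$ contains such energies. Therefore
$\mathfrak h(N_v,E)\leqslant1/(2k)$, and equality again follows from \eqref{e:HS}. By the Thouless
formula, $L_0^v$ and $\pi(1-N_v)$ are boundary values of conjugate harmonic functions. By Privalov's
theorem, they have the same local $\beta$-H\"older regularity for $0<\beta<1$. So
$\mathfrak h(L_0^v,E)=1/(2k)$ as well.
\end{proof}

\end{document}
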